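\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\h}{\mathfrak h}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\mult}{mult}

\title[Classification of symplectic resolutions]{The classification of symplectic resolutions in dimension four, and elementary resolutions in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine exactly which four-dimensional symplectic singularities admit a projective symplectic resolution. Those with a Hamiltonian circle action are given by ADE root data. The others are products, quiver varieties, Slodowy slices, finite quotients of quiver varieties, and three sporadic singularities. In dimension six, under a natural assumption on the grading, we show that there are exactly eight conical symplectic resolutions with second Betti number one. One of them, built from the quintic del Pezzo threefold, disproves a conjecture of Andreatta and Wi\'sniewski.
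\end{abstract}

\maketitle

\section{Introduction to the problem and known results}

A normal complex variety $X$ is \emph{symplectic} if its smooth part carries a symplectic form $\omega$ that extends regularly to resolutions \cite{Bea}. A resolution $Y\to X$ is \emph{symplectic} if the extension is non-degenerate. All our resolutions are projective. We call a variety, or the analytic germ of one, \emph{resolvable} if it has a symplectic resolution. In dimension two the resolvable germs are the Kleinian singularities.

\medskip\noindent\textbf{Problem.} Which symplectic singularities are resolvable?\medskip

For linear quotients $V/G$, Verbitsky \cite{Ver} showed that $G$ must be generated by symplectic reflections. Bellamy, Schmitt and Thiel \cite{BST1,BST2} reduced the question to finitely many groups, all acting in dimension four. For general fourfolds, Wierzba and Wi\'sniewski \cite{WW} settled the isolated case, and the structure of the resolutions was studied in \cite{Wie,AW}. There are also classification results for four-dimensional quiver varieties \cite{LS} and hypersurfaces \cite{Yam}, for torus actions of maximal rank \cite{Nam3}, and for isolated singularities of any dimension \cite{BF,LL}. We solve the problem for all singularities of dimension four.

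By a \emph{cone} we mean an affine symplectic variety with a positive grading for which $\omega$ is homogeneous. The degree of $\omega$ is the \emph{weight} of the cone. A \emph{circle action} is a non-trivial action of $\C^*$ preserving $\omega$ and the grading. Our starting point is the following result \cite{Oda}, which builds on \cite{NO,XZ}.

\begin{theorem}[Odaka]\label{thm:odaka}
Every symplectic singularity is analytically isomorphic to the vertex of a cone whose smooth part carries a hyperk\"ahler cone metric.
\end{theorem}

The answer involves two constructions. For the first, let $R$ be an irreducible ADE root system (possibly empty), $J$ a set of simple roots, $\chi$ an integral weight and $k\ge0$ an integer. Let $\xi$ be the orthogonal projection of $\chi$ to $\h=J^\perp$. Let $\mathcal S\to\h$ be the Brieskorn deformation of the Kleinian singularity of type $R$, restricted to $\h$. Its class group is the weight lattice modulo $\Z J$. Let $\mathcal M_j$ be the divisorial module of class $j\chi$, and $M_j$ its base change along $\C\to\h$, $t\mapsto t\xi$. Put
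\[X(R,J,\chi,k)=\Spec\Big(\bigoplus_{j\ge0}M_j\oplus\bigoplus_{j>0}t^{kj}M_{-j}\Big).\]
The datum is \emph{admissible} if $(\xi,k)\neq(0,0)$, if $J=\emptyset$ whenever $k>0$, and if the following hold.
\begin{enumerate}
\item[(A1)] Every component of $J$ has type $A$, and $\chi$ generates its weight lattice modulo its root lattice.
\item[(A2)] Let $\alpha$ be a root with $(\xi,\alpha)\ne0$, and let $J\cup\{\beta\}$ be a base of $R\cap(\Q J+\Q\alpha)$. Then $\beta$ is the $a$-th node of a component of type $A_{a+b-1}$, and $(\xi,\beta)=\pm1/ab$.
\end{enumerate}
For given $R$ there are only finitely many such $(J,\chi\bmod\Z J)$.

For the second construction, let $F$ be a smooth projective surface on which finitely many curves are given a multiplicity $m\ge2$; the other curves have multiplicity one. Consider the functions on $T^*F$ which, at the general point of each such curve $\{x=0\}$, are polynomials over $\OO_F$ in $\partial_y$, $x\partial_x$ and $x^{m-1}\partial_x^m$. We take the spectrum of this algebra. Without multiplicities these algebras are studied in \cite{FL}. A \emph{configuration} is a finite set of points and irreducible curves on $\PP^2$, or of curves on $\PP^1\times\PP^1$, each with a \emph{length} $a\ge1$. To obtain its variety, blow up the points, and give a curve multiplicity $a+1$ and an exceptional curve multiplicity $a$.

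\begin{theorem}\label{thm:four}
A four-dimensional symplectic singularity is resolvable if and only if it is analytically isomorphic to the vertex of
\begin{enumerate}
\item[(a)] $X(R,J,\chi,k)$ for an admissible datum, or
\item[(b)] the variety of a configuration in Table \ref{tab:list}.
\end{enumerate}
\end{theorem}

We do not claim that the list is free of repetitions. Rows 12 and 14 of Table \ref{tab:list} give the three sporadic singularities, for which we know no other construction.

Call a resolution of a cone \emph{elementary} if $b_2(Y)=1$. Write $\Hilb^n_0$ for the centred Hilbert scheme of $\C^2$, and $M_0(2,2)$ for the centred moduli space of framed rank two sheaves on $\PP^2$ with $c_2=2$.

\begin{theorem}\label{thm:six}
\textup{(a)} The cotangent bundle of the quintic del Pezzo threefold $V_5$ is open in an elementary symplectic resolution $Y_5$. The cone that it resolves has transversal $A_2$ singularities with non-trivial monodromy.

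\textup{(b)} Let $X$ be a six-dimensional cone of weight two whose Poisson bracket is non-degenerate on the (possibly zero) space of functions of degree one. An elementary resolution of $X$ is one of
\[T^*\PP^1\times\C^4,\ \ T^*\PP^2\times\C^2,\ \ \Hilb^3_0\times\C^2,\ \ T^*\PP^3,\ \ T^*Q^3,\ \ \Hilb_0^4,\ \ M_0(2,2),\ \ Y_5.\]
\end{theorem}

Part (a) disproves the conjecture in \cite[Section 4.2]{AW} that such monodromy never occurs. The hypothesis in (b) covers cones of weight one, after doubling degrees. It also covers hyperk\"ahler cones on which $\mathrm{Sp}(1)$ acts, as \cite{NO} conjectures to happen always. We do not remove this hypothesis. Theorem \ref{thm:four} needs no such assumption.

The key tool is that resolvability survives the deletion of divisors. Deleting enough of them leaves one of four basic varieties, and the deleted divisors are recorded by elementary projective geometry. Since the exceptional divisors must form a Dynkin diagram, few possibilities remain. Theorem \ref{thm:four} follows from Propositions \ref{prop:cone}, \ref{prop:circle}, \ref{prop:circle2}, \ref{prop:two}, \ref{prop:one} and \ref{prop:exist}.

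\section{Open subsets of symplectic resolutions}

Let $X$ be an affine symplectic variety which is a fourfold or a cone. We use the minimal model program over $X$ \cite{BCHM}. If one $\Q$-factorial terminalization $Y$ of $X$ is smooth, then all are \cite{WW,Nam1}. They all have the same prime divisors.

\begin{lemma}\label{lem:open}
Let $U\to X$ be a crepant birational morphism from a quasi-projective symplectic variety. Then $U$ is open in a projective crepant partial resolution of $X$. If $X$ is resolvable, then so is $U$, and a smooth $U$ is open in a symplectic resolution of $X$.
\end{lemma}
\begin{proof}
Every divisor of $U$ appears on $Y$. A very ample linear system on $U$ transforms into a movable one on $Y$. Sections of its multiples restrict to $U$ and define a quasi-finite birational morphism from $U$ to the ample model. This is an open immersion, and the ample model is dominated by a $\Q$-factorial terminalization of $X$.
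\end{proof}

\begin{lemma}\label{lem:delete}
Let $Y\to X$ be a symplectic resolution of a fourfold and $D\subset Y$ a divisor. Then $X'=\Spec\OO(Y\setminus D)$ is a resolvable symplectic variety. If $D$ is prime and not exceptional, then after flops $Y\setminus D$ is a resolution of $X'$.
\end{lemma}
\begin{proof}
A non-exceptional prime divisor is movable, so it is semiample after flops. Its complement is then the preimage of an affine open subset of its ample model. Repeat this until only exceptional components of $D$ remain. Deleting those does not change the functions.
\end{proof}

The kernel of $\omega$ foliates each divisor by \emph{characteristic curves}. On an exceptional divisor $E_i$, the general one is a component $c_i$ of the fibre over a transversal Kleinian singularity. Flops do not affect general characteristic curves. The next statement is due to Wierzba \cite{Wie}; see also \cite[Section 4]{AW}. It only concerns codimension two, so it does not need $Y$ to be smooth.

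\begin{lemma}\label{lem:dynkin}
Join $E_i$ and $E_j$ by $(E_i\cdot c_j)(E_j\cdot c_i)$ edges. The result is a union of Dynkin diagrams, obtained by folding those of the transversal singularities. The classes of the $E_i$ are linearly independent.
\end{lemma}

Let $Y$ resolve a cone of weight $\ell$. The grading lifts to $Y$, and $Y$ is the union of the attracting sets $Y_K$ of the fixed components $K$. We use the following standard facts; compare \cite{BF,LL}.
\begin{itemize}
\item The weights along $K$ come in pairs $(a,\ell-a)$. The codimension of $Y_K$ is the number of negative weights. The local cohomology of $\OO_Y$ along $Y_K$ lies in degrees at least the sum of their absolute values.
\item We have $H^i(Y,\OO_Y)=0$ for $i>0$. Fixed curves are rational, since $Y$ has no odd cohomology \cite{Kal}.
\item Exactly one component $F_0$, the \emph{source}, has an open attracting set, and it is rationally connected. For $\ell=1$ this open set is $T^*F_0$. For $\ell=2$ it is locally $T^*F_0$ times a symplectic vector space, and it is determined by the symplectic bundle $V$ of tangent vectors of weight one.
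\end{itemize}

\begin{proposition}\label{prop:cone}
A resolvable germ of dimension four is the vertex of a resolvable cone which has a circle action or has weight at most two.
\end{proposition}
\begin{proof}
Take the cone $X$ of Theorem \ref{thm:odaka}. The given resolution is the ample model of a local divisor class. This class comes from $X$, because $X$ is graded with rational singularities \cite{Fle}. Its ample model over $X$ is smooth near the central fibre, hence everywhere.

If the Reeb field generates a torus of rank at least two, a subtorus gives a circle action. Otherwise $(X\setminus0)/\C^*$ is a Fano orbifold, since $X\setminus0$ has only transversal Kleinian singularities. Its K\"ahler--Einstein metric is an orbifold metric \cite{LT}. We conclude as in \cite[Section 2]{LL}. The link is a compact orbifold, so its Killing fields $\mathfrak{sp}(1)$ integrate to an action of $\mathrm{Sp}(1)$. Hence all degrees are integers when $\omega$ has degree two.
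\end{proof}

\section{Circle actions}

We combine the Duistermaat--Heckman formula with the usual description of a $\C^*$-variety by divisors on its quotient. Namikawa treats tori of maximal rank in a related way \cite{Nam3}.

\begin{proposition}\label{prop:circle}
A resolvable four-dimensional cone with a circle action is $X(R,J,\chi,k)$ for an admissible datum.
\end{proposition}
\begin{proof}
Let $T=\C^*$ act faithfully. Let $\mathcal Y\to H^2(Y,\C)$ be the universal Poisson deformation and $\mathcal X$ its affinization. The general fibre $X_\lambda$ is smooth \cite{Nam2}. Together with the homogeneous moment map $t$ we obtain a map
\[\mathcal Y\to B=H^2(Y,\C)\times\C=H^2_T(Y,\C).\]

For a general linearization, the GIT quotient $\mathcal Q$ of $\mathcal Y$ is a locally trivial family over $B$ of symplectic surfaces with cyclic quotient singularities. It is projective and birational over $\mathcal X/\!\!/T$. Its central fibre $Q$ is therefore connected, and maps onto an affine variety of dimension at least two. So $Q$ is a crepant partial resolution of a Kleinian singularity. Let $R$ be its type and $J$ the set of curves of the minimal resolution contracted in $Q$.

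Since $H^1(Q,\OO_Q)=0$, the family $\mathcal X/\!\!/T$ is the pullback of $\mathcal S$ along the period map $\kappa\colon B\to H^2(Q,\C)=\h$. By Duistermaat--Heckman, $\kappa$ is the Kirwan map. It is surjective: a line bundle on $Q$ extends to $\mathcal Q$, pulls back to the stable locus, and extends equivariantly to $\mathcal Y$. Let $\chi$ be the class of the Seifert $T$-bundle over $\mathcal Q$. Then $\kappa(0,t)=\pm t\xi$, and (A1) holds because the stable locus is smooth over $B$.

By faithfulness, the fixed locus of $T$ on $X_\lambda$ consists of isolated points with weights $\pm a,\pm b$, where $\gcd(a,b)=1$, and of surfaces with normal weights $\pm1$. Let $k$ be the number of these surfaces. On the $i$-th one, $t$ is a linear function $l_i(\lambda)$. This surface is isomorphic to the fibre of $\mathcal X/\!\!/T$ over $(\lambda,l_i(\lambda))$, so $J=\emptyset$ if $k>0$.

General orbits are free and closed in every fibre of $\mathcal X$. With Luna's slice theorem on $X_\lambda$, this shows that $\mathcal X\to\mathcal X/\!\!/T$ contracts no divisor. In codimension one it is a torsor, except along $t=l_i(\lambda)$, where it has the form $uv=t-l_i(\lambda)$. So the weight spaces of $\OO(\mathcal X)$ are the pullbacks of $\mathcal M_j$ and $\prod_i(t-l_i)^j\mathcal M_{-j}$ for $j\ge0$. Setting $\lambda=0$ gives $X=X(R,J,\chi,k)$. Here $(\xi,k)\ne(0,0)$ because $X$ has no non-constant units.

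Finally, let $(\xi,\alpha)\ne0$. The line $t\mapsto\kappa(\lambda,t)$ meets $\alpha^\perp$ at a general point. There $\mathcal Q$ has an exceptional curve, which must lie over an isolated fixed point. The reduction of $\C^4$ with weights $\pm a,\pm b$ is $xy=z^a(z-t)^b$, and $\chi$ has degree $\pm1/ab$ on its exceptional curve $\PP(a,b)$. This is (A2).
\end{proof}

\begin{proposition}\label{prop:circle2}
For an admissible datum, $X=X(R,J,\chi,k)$ is a resolvable cone.
\end{proposition}
\begin{proof}
Let $k>0$. Then $\chi$ is zero or conjugate to a minuscule weight. In the first case $X$ is a product of two surfaces. In the second, take the affine quiver of $R$ with its minimal imaginary root. Join the extending vertex to the minuscule vertex by a path of $k$ edges, with dimensions one. The path reduces to $uv=t^k$, where $u,v$ have weights $\pm\chi$, so the quiver variety is $X$. Its dimension vector is indivisible, so it is resolvable.

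Let $k=0$. Choose small partial resolutions $\mathcal S^\pm\to\mathcal S$ whose fibres have singularities of type $J$ and on which $\pm\xi$ is nef. By Kawamata--Viehweg vanishing, the modules $\mathcal M_{\pm j}=H^0(\mathcal S^\pm,\pm j\chi)$, $j\geq0$, are flat over $\h$ and commute with base change. So $\mathcal X=\Spec\bigoplus\mathcal M_j$ is flat over $\h/\C\xi$ with central fibre $X$. It is of finite type by semiampleness.

By (A1), the Seifert bundles of $\chi$ over $\mathcal S^\pm$ are smooth over $\h$. They are symplectic over $\h/\C\xi$. Indeed, for divisible $N$, their quotients by $\mu_N$ arise from Kronheimer's quiver construction on replacing the gauge group by the kernel of the character $N\xi$.

The central fibres of the two bundles agree in codimension one and have ring of functions $\OO(X)$, so $X$ is normal. They resolve the open subsets of $X$ where some function of positive, respectively negative, weight is non-zero. These cover all of $X$ but one point. As $\xi\ne0$ there are no non-constant units, so a combination of the two gradings is positive. A positively graded variety which is canonical off its vertex and has a volume form of positive degree is canonical. So $X$ is a cone.

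A general fibre of $\mathcal X$ is a Seifert bundle except over finitely many points. By (A2), the base near each of them is $xy=z^a(z-t)^b$ with $\gcd(a,b)=1$, and $\chi$ generates its class group. The corresponding Cox ring is regular. So $X$ has a Poisson smoothing, and is therefore resolvable \cite{Nam2}.
\end{proof}

\section{Boundary divisors}

Let $F$ be a surface and $w$ a divisorial valuation of $\C(F)$. Choose coordinates $x,y$ at a general point of $w=\{x=0\}$ on some model, with momenta $p_x,p_y$. For $e\ge0$ define a valuation of $\C(T^*F)$ by
\[v_{w,e}\Big(\sum f_{ij}\,(xp_x)^ip_y^j\Big)=\min\big(e\,w(f_{ij})+i\big),\qquad f_{ij}\in\C(F).\]
For $e\ge1$ let $D_{w,e}$ be the corresponding divisor. In the product of the $(y,p_y)$-plane with the minimal resolution of $x\zeta=(xp_x)^e$, the components of $\{x=0\}$ are $D_{w,1},\dots,D_{w,e}$. We call this the \emph{standard chart}.

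\begin{lemma}\label{lem:val}
Let $D$ be a divisor over $T^*F$ which is invariant under scaling of the fibres, and along which $\omega$ is regular and non-degenerate. Then $D$ is a divisor on $T^*F$ dominating $F$, or $D=D_{w,e}$.
\end{lemma}
\begin{proof}
Let $v$ be its valuation. The Liouville form $\theta$ is regular along $D$. If $v$ is trivial on $\C(F)$, it follows that the momenta are regular along $D$. Then $D$ has a centre on $T^*F$ and discrepancy zero, so it lies on $T^*F$.

Otherwise $v$ restricts to $ew$ with $w$ divisorial. Put $a=xp_x$, so that $\theta=a\,dx/x+p_y\,dy$. The forms $dx/x$ and $dy$ are part of a basis of the logarithmic forms along $D$. Hence $v(a)\ge1$ and $v(p_y)\ge0$. The form
\[\omega^2=2a\,\frac{da}a\wedge\frac{dx}x\wedge dp_y\wedge dy\]
has order zero. So $v(a)=1$ and the four factors are a basis. The residues of $y$, $p_y$ and $a^e/x$ are then algebraically independent, which means $v=v_{w,e}$.
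\end{proof}

From here until Section \ref{sec:six}, $X$ is a resolvable cone of dimension four. A \emph{presentation} of $X$ is a graded birational symplectic morphism $U\to X$. In weight one, $U=T^*F$ with $F$ smooth and projective. In weight two, $U=\C^4$ or $T^*\PP^1\times\C^2$, with linear coordinates of degree one. The finitely many divisors of $Y$ that do not lie on $U$ are the \emph{boundary divisors}. They are invariant, and they determine $\OO(X)\subset\OO(U)$.

In weight two, let $\iota$ be the action of $-1\in\C^*$. Then $U/\iota$ contains $T^*\C^2\setminus\{\eta=0\}$, with coordinates $t,s$ and momenta $\tau,\eta$, and the double cover is given by $\sqrt\eta$. Explicitly, $\eta=y^2$ and
\begin{align*}
s&=x/y&&\text{on }T^*\PP^1_t\times\C^2_{x,y},\\
t&=u/y,\quad s=(xy-uu')/2y^2&&\text{on }\C^4_{x,y,u,u'}.
\end{align*}
We take general such coordinates. A boundary divisor is unramified over $Y/\iota$. By Lemma \ref{lem:val} it lies over some $D_{w,e}$ with $v_{w,e}(\eta)$ even, and we give it the same name.

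In either weight, the \emph{chain} of $w$ is the sequence of those $D_{w,e}$ which are not on $U$ and, in weight two, have $v_{w,e}(\eta)$ even.

\begin{lemma}\label{lem:chain}
\textup{(a)} The boundary divisors form initial segments of chains.

\textup{(b)} Suppose that $U$ is projective over $\Spec\OO(U)$. Then the non-exceptional boundary divisors are the last members of the segments. Hence shortening or omitting segments gives a resolvable cone with exactly the remaining boundary divisors.
\end{lemma}
\begin{proof}
(a) For $f$ polynomial in the momenta, $v_{w,e}(f)$ is concave in $e$ and non-negative at $e=0$. So if $D_{w,e}$ lies on $Y$, each earlier member of the chain has a centre on $X$. Being crepant, it lies on $Y$.

In weight two the functions on $X/\iota$ have the form $f/\eta^k$. The same argument applies once $v_{w,e}(\eta)$ is affine in $e$. If $w$ is a curve, then $v_{w,e}(\eta)$ is $1-e$ or $0$ for all $e\ge1$, and we start from $e=1$. If $w$ is centred at the origin, then $\partial_s$ is dual to $dt$ under $dt\wedge ds$. With $A$ the log discrepancy, this gives
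\begin{equation}\label{eq:eta}
v_{w,e}(\eta)=-e\,(A(w)-w(t)),\qquad e\ge0.
\end{equation}

(b) Take the standard chart over a small neighbourhood of a general point of $w$. In weight two, remove the closure of $\{\eta=0\}$, pass to the double cover, and keep only the unramified rays of the toric factor. By Lemma \ref{lem:open} this chart is open in a resolution. So all members but the last are exceptional. Moreover, if $D=D_{w,e}$ is not exceptional, its general characteristic curve is an affine line inside the chart. This line meets no other boundary divisor except the predecessor of $D$.

Suppose that deleting $D$ makes an exceptional boundary divisor $D'$ non-exceptional. Then the general characteristic curve of $D'$ meets $D$, so $\omega$ is non-zero on a component of $D\cap D'$. Hence the general characteristic curve of $D$ meets $D'$, and $D'$ is the predecessor of $D$. Repeated deletion ends with $\Spec\OO(U)$, which is resolved by $U$ and so has no boundary divisors. Thus every exceptional boundary divisor is a predecessor.
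\end{proof}

\section{Cones of weight two}\label{sec:two}

\begin{proposition}\label{prop:two}
If $X$ has weight two and $\iota\ne1$, then $X$ has a circle action.
\end{proposition}

The source of $Y$ is a point or $\PP^1$. In the second case $V=\OO(k)\oplus\OO(-k)$, and the open attracting set is the cotangent bundle of the total space of $\OO(k)$. For $k\ge1$ its functions extend to the cotangent bundle of the orbifold $\PP(1,1,k)$. So $k\le1$ by Lemma \ref{lem:open} and \cite{Ver}. For $k=1$, the Mukai flop of $T^*\PP^2$ has an isolated source. Thus $X$ has a presentation.

A boundary divisor has \emph{curve type} if $\iota$ preserves its general characteristic curve, and \emph{point type} otherwise. The standard chart shows that $D_{w,e}$ has curve type when $w$ is a curve transverse to $\partial_s$.

\begin{lemma}\label{lem:poles}
Let $X'$ arise from $X$ by deleting a non-exceptional boundary divisor $D$. Put $k_d=\dim\OO(X')_d/\OO(X)_d$. Elements of $\OO(X')_d$ have poles of order at most $d$ along $D$, and the following hold.
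\begin{enumerate}
\item[(a)] If $D$ has curve type, then $k_2\le\max(2k_1-1,0)$.
\item[(b)] If $D$ has point type, then $k_1\le1$. If $k_1=0$, then $k_2\le1$, and every element of $\OO(X')_2$ vanishing on the $\iota$-fixed surfaces of a resolution lies in $\OO(X)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $Y$ so that $Y\setminus D$ resolves the cone $X'$. Then $D$ is the union of one $Y_K$ and of attracting sets of codimension two. So $\OO(X')/\OO(X)=H^1_D(\OO_Y)$ embeds in the space of polar parts along $Y_K$, with equality in degree one. The weights along $K$ are $(0,2,-m,m+2)$ with $m$ odd in case (a), and $(1,1,-m,m+2)$ in case (b). For $m\ge3$ there are no polar parts of degree at most two.

In case (a) with $m=1$, those of degree $d\le2$ form $H^0(\PP^1,N^d)$, where $N=\OO(D)|_K$. In case (b), let $z$ be the coordinate of weight $-m$. For $m=1$ the polar parts of degree one are spanned by $1/z$. For $m=2$ there are none, and those of degree two are spanned by $1/z$. This pole is visible on the $\iota$-fixed surface through $K$.
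\end{proof}

Call the first member of a segment an \emph{object}. By Lemma \ref{lem:chain}, every set of objects defines a resolvable cone. Its functions of degree two form the Lie algebra of the common stabilizer of these objects in $\mathrm{Sp}_4$, respectively $\mathrm{SL}_2\times\mathrm{SL}_2$.

\subsection{The case $U=\C^4$}
A single object has $k_1>0$, so $m=1$. If it has curve type, the polar parts of linear forms map $K$ to $\PP^3$ by a complete linear system. We cannot have $k_1=1$. Indeed, three independent linear forms would then vanish on $D$, so they would Poisson commute. Hence the centre of $D$ on $\PP^3$ is a rational normal curve. It is Legendrian by Lemma \ref{lem:val}, so it is a line or a twisted cubic. It determines the chain.

If the object has point type, the linear forms regular along $D$ are those vanishing at some $p\in\PP^3$. Their bracket has rank two and factors through restriction to $D$. So in suitable Darboux coordinates $v(y)=-1$ and $v(x)>0$, while $u,u'$ have independent residues. Thus $w$ is the monomial valuation with $w(t)=1$, $w(s)=2$. The chain consists of the monomial valuations with values $(e+1,-e,0,0)$ on $(x,y,u,u')$, and it depends only on $p$.

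The hyperplane $p^\perp\subset\C^4$ is then exceptional, with characteristic curves parallel to $p$. By Lemma \ref{lem:dynkin}, the graph joining non-orthogonal points is a forest.

Suppose that a twisted cubic occurs. No linear form vanishes on it, so any object added to it has $k_1=0$. By Lemma \ref{lem:poles}, another curve would be invariant under its stabilizer $\mathrm{SL}_2$, which is impossible. Likewise each point is fixed by a Borel subgroup, so it lies on the cubic. No two such points are orthogonal. So there are at most two, and a torus preserves everything.

Now suppose that only lines and points occur. For complementary Lagrangian planes $L,L'$, let $h$ be the circle acting on them with weights $1$ and $-1$.

\smallskip\noindent$(*)$ \emph{If a set of objects lies in $L\cup L'$, then $h$ preserves every object in their linear span.}\smallskip

Indeed, take a resolution for this set that contains $\C^4$. Each $\iota$-fixed surface is the closure of some $T^*K$, with $K$ birational to one of the lines. As $h$ is trivial on $K$, its moment map vanishes on the surface. Adding the new object has $k_1=0$, so Lemma \ref{lem:poles} gives $(*)$.

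If there is no line, choose a basis of the span from among the points. Two-colour the forest, put the two colours into $L$ and $L'$, and apply $(*)$. Two lines cannot meet, since adding the second would give $(k_1,k_2)=(1,2)$. So $(*)$ also settles the case of several lines.

Let there be exactly one line $L$. If $p$ is a point off $L$, apply $(*)$ to every $L'\ni p$. This shows that no other point off $L$ lies in $L+p$. So $(*)$ finishes the proof if two points off $L$ are orthogonal, or if there is at most one such point. Otherwise there are exactly two, $p$ and $p'$, and each point on $L$ is orthogonal to one of them. The circle that acts on $p,p'$ with weights $1,-1$ and preserves $L$ then fixes all objects.

\subsection{The case $U=T^*\PP^1\times\C^2$}
Here $X/\iota$ is dominated by $T^*(\PP^1_t\times\PP^1_s)$. Consider a single object. If $w$ is a curve other than a \emph{vertical} line $t=\mathrm{const}$, then $k_1\le2$, so $k_2\le3$. Its stabilizer has dimension at least three, so it is a \emph{horizontal} line or the \emph{graph} of a M\"obius transformation.

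The blow-up of a point does not occur as $w$. It has $(k_1,k_2)=(1,2)$, which excludes curve type. Moreover $\tau$ and $\eta$ have double poles with non-constant ratio, which excludes point type.

For any other exceptional $w$, apply \eqref{eq:eta} and its analogue for $\tau$. The bound on poles forces $e=1$, and forces $w$ to be the $(1,2)$-weighted blow-up along a non-vertical direction. If this direction is horizontal, we can use the object in place of the fibre of $U$ over its value of $t$. This gives the case $k=1$ above, so $X$ is presented by $\C^4$. We may therefore assume that the direction is the \emph{jet} of a graph.

We apply Lemma \ref{lem:dynkin} to $X/\iota$. The conormals of horizontal lines form an exceptional divisor $E_0$. It is adjacent to $D_{w,1}$ for each vertical line and each graph $w$ among the objects. For a jet $j$, the conormals of the graphs through $j$ form an exceptional divisor $E_j$: a conormal section with a double pole at $j$ is a complete curve in the standard chart. This divisor is adjacent to every vertical line.

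Two M\"obius transformations are tangent when their ratio has trace $\pm2$. So for jets $j,j'$ at different points, a general graph through $j$ is tangent to two graphs through $j'$. One of the tangencies is at $j$ itself exactly when $j,j'$ lie on a common graph. Hence $E_j,E_{j'}$ are joined by one edge in that case, and by four otherwise. So they do lie on a common graph.

It follows that, in the presence of a jet, the jets and vertical lines involve at most two values of $t$. Otherwise the diagram has a cycle. The same holds in the presence of a graph, since $E_0$ has at most three neighbours. We conclude with Lemma \ref{lem:poles}.
\begin{itemize}
\item If a graph occurs, there is no other graph and no horizontal line, and all jets lie on the graph. A torus in its stabilizer preserves everything.
\item If jets occur at two points, there is exactly one at each. They leave no function of degree one, so the torus fixing them preserves all other objects.
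\item In the remaining case all jets are at one point. Two jets or horizontal lines with different values of $s$ leave no function of degree one, so there is no third value. We scale $t$ and $s$ together if there is a jet, and $s$ alone otherwise.
\end{itemize}
This proves Proposition \ref{prop:two}.\qed

\section{Cones of weight one}\label{sec:one}

\begin{lemma}\label{lem:config}
If $X$ has weight one, it is the variety of a configuration. This has at most four points, no three of them collinear. The source of any resolution is a del Pezzo surface of degree at least five.
\end{lemma}
\begin{proof}
Extract from the source all $w$ for which $D_{w,1}$ lies on $Y$. This gives a normal projective surface $F$. For $F^\circ\subset F$ affine, the reflexive symmetric tensors on $F^\circ$ define a symplectic variety by Lemma \ref{lem:delete}. Its quotient by $\C^*$ is $F^\circ$, so $F$ has quotient singularities \cite{BGLM}. The cotangent bundle of the associated orbifold maps to $X$. By Lemma \ref{lem:open} and \cite{Ver}, $F$ is smooth.

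The same argument forbids contracting a smooth rational curve of self-intersection at most $-2$ on $F$. So $F$ is $\PP^1\times\PP^1$, or the blow-up of $\PP^2$ in distinct points with no three collinear. Lemma \ref{lem:chain} now gives the configuration, the lengths being those of the segments.

The covectors vanishing on the fibres of a conic bundle on $F$ form an exceptional divisor. Five points of length one would give ten such divisors with $b_2=6$, contradicting Lemma \ref{lem:dynkin}.
\end{proof}

Two operations on plane configurations preserve $X$. One is the Cremona transformation at three of the points. The other is projective duality, which comes from the Mukai flop of $T^*\PP^2$. Duality preserves lengths, because a length counts the boundary divisors with a given centre on $\PP(T^*\PP^2)$. Also, $b_2(Y)$ is the sum of the lengths plus the Picard number of $\PP^2$ or $\PP^1\times\PP^1$.

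We now describe the diagram of Lemma \ref{lem:dynkin}. A curve $C$ of multiplicity $m$ on $F$ gives the string of nodes $D_{C,1},\dots,D_{C,m-1}$. The characteristic curves of the first are affine lines in cotangent spaces, parallel to the conormal of $C$. So this node is joined to the node of a conic bundle $r$ by $C\cdot r$ edges.

In a plane configuration, a line $\ell$ gives the node $T^*\PP^2|_\ell$, and a point $P$ gives the dual node. A curve $C$ of degree $d\ge2$ and class $d^*$ gives both $q=T^*\PP^2|_C$ and the dual node $q^*$. A member of length $a$ has a \emph{tail} of $a-1$ further nodes, attached to its node, or to both $q$ and $q^*$. Counting the intersections of a general line through $P$, or tangent to $C$, with the curves, and dually, gives these numbers of edges:
\[
\begin{array}{c|c|c|c}
P,\ell\ \ (P\notin\ell)&P,q&\ell,q^*&q,q^*\\\hline
1&d-\mult_PC&d^*-\mult_\ell C^\vee&(d-2)(d^*-2)
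\end{array}
\]
Two non-linear curves would give at least four edges, so there is at most one.

\begin{proposition}\label{prop:one}
If $X$ has weight one and no circle action, it occurs in Table \ref{tab:list}.
\end{proposition}
\begin{proof}
No one-dimensional torus preserves the configuration. We use throughout that a connected Dynkin diagram is a tree with at most one branch point or multiple edge, and that it contains no affine diagram.

\emph{Curves on $\PP^1\times\PP^1$.} If all curves are fibres, we get row 1. Otherwise exactly one curve $C$ is joined to both rulings $r_1,r_2$, and it has bidegree $(1,1)$ or $(1,2)$.

If $C$ is the diagonal, the fibres meet it in at least three points. So two fibres are attached to $r_1$ and one to $r_2$, which gives row 2. If $C$ is $y=x^2$, the diagram is a path containing $r_1=C-r_2$. So there is exactly one fibre, and it avoids $(0,0)$ and $(\infty,\infty)$. This gives rows 3 and 4.

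\emph{A curve of degree at least three.} Since $(d-2)(d^*-2)\le3$, after duality $C$ is a singular cubic. It has length one, as there is no triangle. If $C$ is nodal, the edge $q=q^*$ is double. The only possible further member is then the node, which gives row 13.

If $C$ is cuspidal, it is self-dual and we need a further member. This is not the flex line: the orbifold would have a point with the dihedral group of order $12$, contradicting Lemma \ref{lem:open} and \cite{Bel}. Dually it is not the cusp. Every other member gives a multiple edge. So there is just one, and after duality it is a smooth point $P\in C$ other than the flex. The path $q^*-q=P$ allows length at most two, which gives row 14.

\emph{A conic $Q$.} All points are joined to $q$ and all lines to $q^*$. So at most one point--line pair is non-incident, and none is if $Q$ has length at least two. Each point or line marks one or two points of $Q$, by tangency or intersection. At least three points are marked. Points off $Q$ and secants give double edges, so there is at most one of each.

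Suppose there is neither. If both points and tangents occurred, there would be two non-incident pairs. So after duality there are only points on $Q$, and we get row 7.

Suppose there is a point $P\notin Q$ and no secant, or dually. If some tangent $\ell$ misses $P$, the diagram contains $q=P-\ell-q^*$. This extends only at $q^*$, by a tangent through $P$, which gives row 11. Otherwise the third marked point is a point $P'\in Q$ of the configuration, and the diagram contains $P=q-P'$. Without a tangent we get rows 9 and 10 with $b=0$. With a tangent $\ell$ through $P$ we get $P=q-P'-\ell-q^*$, which is row 12.

Suppose there are both $P\notin Q$ and a secant $s$. Then $q$ and $q^*$ lie in different components, so every point lies on every line. We may add a point of $s\cap Q$ or a tangent through $P$, but not both. After duality we get rows 8, 9 and 10.

\emph{Four points and some lines.} The blow-up is the quintic del Pezzo surface. Its five conic bundles and ten $(-1)$-curves are the vertices and edges of the complete graph $K_5$. Any other line would be joined to at least four conic bundles, so only $(-1)$-curves have multiplicities. The diagram is Dynkin exactly when the edges of multiplicity at least two form disjoint paths as in row 5, or with multiplicities $(2,5)$.

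We exclude $(2,5)$. Choose a conic bundle containing both curves in its fibres. Delete the divisor of the other component of the fibre containing the curve of multiplicity five, and reduce the remaining multiplicities to one. We obtain a resolvable cone from a conic bundle on the sextic del Pezzo surface. Its three special fibres have total multiplicities $n=2,3,5$. The circle acting along the fibres has two fixed curves and two isolated fixed points.

Let $\mu$ be its moment map. In toric coordinates near a special fibre $t=0$, an invariant function is a sum of terms $t^{-i}g(t\tau,\mu)$. For $i>0$, each component of multiplicity $m$ forces $g$ to be divisible by the $im$-th power of its own linear form. Hence $\deg g\ge in$. So the reduction at $\mu=0$ consists of tensors on the orbifold line $(2,3,5)$, and $R=E_8$ in Proposition \ref{prop:circle}. As $k>0$ and $E_8$ has no minuscule weight, $\chi=0$. Then there are no isolated fixed points, a contradiction.

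\emph{The remaining case.} We may now assume that every equivalent configuration consists of at most three points and at most three lines. Two points and two lines are preserved by a torus unless they give a cycle. So after duality there are three points $P_1,P_2,P_3$. Every line contains one of them, since otherwise its Cremona transform is a conic.

As there is neither a torus nor a cycle, exactly two lines are not sides of the triangle, say $f_1\ni P_1$ and $f_2\ni P_2$. The side $P_1P_2$ is absent, for otherwise the dual configuration has a line missing all three points. By the Cremona transformation, $P_3$ has length one.

For $i=1,2$, let $P_i$, the opposite side and $f_i$ have lengths $\alpha_i+1$, $\sigma_i$ and $\phi_i+1$. The Cremona transformation exchanges $\alpha$ and $\sigma$, and $\sigma_1\sigma_2=\alpha_1\alpha_2=0$. If $\sigma_1>0$, then $f_2$ plays the role of $P_3$ in the dual configuration. So $\phi_2=0$, and duality acts by
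\[(\alpha_1,\alpha_2;\ \sigma_1,0;\ \phi_1,0)\longmapsto(\sigma_1-1,\phi_1;\ 0,\alpha_2+1;\ 0,\alpha_1).\]

If $\alpha=\sigma=0$, the diagram is $A_5$, $D_6$ or $E_7$. Otherwise we may take $\sigma_1>0$. If $\phi_1>0$, then $\alpha_1=0$, since there is only one branch point. So, dualizing if necessary, we may take $\phi=0$. If $\alpha_1>0$, duality followed by the Cremona transformation forces $\sigma_1=1$. Symmetrically $\alpha_1=1$, and we have $D_7$. If $\alpha_1=0$, the same two steps lower $\sigma_1$ and raise $\alpha_2$, until $\sigma=0$. All these cases are in row 6.
\end{proof}

Outside row 6, the exceptional divisors found above already number $b_2(Y)$. So there are no others, and unfolding the diagrams gives the transversal types in Table \ref{tab:list}.

\section{Existence}

\begin{proposition}\label{prop:exist}
Every entry of Table \ref{tab:list} is a resolvable cone.
\end{proposition}

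By Lemma \ref{lem:delete}, we need only treat maximal entries and large parameters. Row 1 is clear. Row 7 is dual to the symmetric square of an orbifold line, so it is resolved by a Hilbert scheme.

For most other rows we exhibit a resolvable cone without non-constant functions of degree at most that of $\omega$. It has no circle action, so it occurs in the table by Propositions \ref{prop:two} and \ref{prop:one}. We then identify the entry by its invariants.

\subsection{Quiver varieties and Slodowy slices}
For the transversal types of the following quiver varieties see \cite{LS,BS}. By \cite{MN}, the line bundles on their resolutions come from characters of the gauge group. Dimension vectors on Dynkin quivers are written as weights.

Take $A_n,D_6,D_7,E_7$ with $\varpi_i+\varpi_j$ equal to $\varpi_3+\varpi_{n-2}$, $2\varpi_6$, $\varpi_6+\varpi_7$, $2\varpi_7$ respectively. Attach a new vertex of dimension one at $i$ and another at $j$. There is a single transversal singularity, of the given type, and $b_2$ exceeds its rank by one. This realizes row 6, with the stated transversal types.

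Next take the slices in the nilpotent cone to the distinguished orbits $[2n-5,5]$ in $D_n$, $E_8(a_2)$, $[2n-3,3,1]$ in $B_n$, and $F_4(a_2)$. Here $b_2$ is the rank \cite{LNSS}, and the transversal types are $D_n$, $E_8$, $A_{2n-1}$ and $E_6$. This realizes rows 2 and 3. The last slice lies in row 4 or row 14. It is a complete intersection of degrees $2,6,8,12$, so its degree cannot be the number $23/1320$ found below for row 14. Hence it realizes row 4.

For row 5, join a vertex of dimension two to the node $i$ of some Dynkin quivers with dimension vectors $2\varpi_i$. Use
\[(A_1,\varpi_1)+(D_a,\varpi_1)+(D_b,\varpi_1),\qquad(E_7,\varpi_7)+(D_b,\varpi_1),\qquad(D_{10},\varpi_{10}).\]
These are the transversal types, and $b_2$ is their total rank. The only competing entries are a product and a Slodowy slice. On those, the degrees $\theta_i$ of a line bundle on the curves $c_i$ are arbitrary. On our quiver varieties $\sum\alpha_i\theta_i$ is even, where $\alpha$ is the dimension vector, and some $\alpha_i$ is odd. So row 5 is realized.

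\subsection{Finite quotients}
Consider the following quivers with automorphisms.
\begin{enumerate}
\item[(i)] The McKay quiver of a group of type $D$ or $E_7$, with a path of $2a$ edges joining the trivial character to a character $\epsilon$ of order two. The involution tensors by $\epsilon$ and reverses the path.
\item[(ii)] The quiver for $A_{2a-1}$ in row 6, with its reflection.
\item[(iii)] Two vertices joined by three paths of $2a$ edges. The group $S_3$ permutes the paths, and transpositions also exchange the two ends.
\end{enumerate}
The dimensions along the paths are one. In each case a general invariant stability condition is generic, so the group acts on a resolution.

Let $\sigma$ be one of the involutions. At a fixed point it lifts to the representation, with traces $\delta_i\equiv\alpha_i\pmod 2$ at the fixed vertices. Its trace on the tangent space is $2-(\delta,\delta)$, computed on the fixed subquiver. Exactly one fixed vertex has odd dimension, and it is isolated there. So the trace is divisible by eight, hence zero, and the fixed locus is a surface. In (ii) and (iii) this surface is a single quiver variety of the split quiver, as in \cite{HeL}, so it is connected.

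In (iii), an element of order three has trace $-2$, so its fixed points are isolated. Each is determined by the ratio of the eigenvalues at the two ends, and so is fixed by $S_3$. Thus the only singularities of the quotients are transversal $A_1$ and $\C^4/S_3$, and the quotients are resolvable. For large $a$ they have no functions of degree one or two.

Each of the quiver varieties has a transversal $A_{2a-1}$ along the Kleinian surface of an affine subquiver. On that subquiver $\sigma$ tensors by a character, so it fixes the surface pointwise. It reverses the $A_{2a-1}$ diagram, so the quotient has a transversal $D_{a+2}$.

In (i) there is a second transversal singularity, given by the roots orthogonal to the minuscule weight. It has type $D_{n-1}$, $A_{2n-1}$ or $E_6$. The moment map is non-zero along it and is negated by $\sigma$. So it keeps its type in the quotient and acquires monodromy. This realizes rows 8, 9 and 10.

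The quotients (ii) and (iii) have $b_2=a+1$, so they lie in rows 11 and 13. In these rows the Cartan determinant is two. So the class group has order at most two, and there is at most one double cover unramified in codimension one. It is resolvable in (ii), but not in (iii), because of the isolated fixed points. Hence both rows are realized.

\subsection{The sporadic entries}
We use the dual configurations. For row 14 this is a cuspidal cubic of multiplicity two and a general tangent $\ell$ of multiplicity three. For row 12 it is a conic $Q$, a secant $s$ and a tangent $\ell$, all of multiplicity two, with a point $P\in s\cap Q$ blown up. Let $H$ be the class of a line and $B$ the exceptional curve.

Both define orbifolds $\mathcal F$, with local groups $\mu_m\times\mu_n$ at nodes, $S_3$ at the cusp and $\mu_m\wr S_2$ at tacnodes. Let $Z$ be the orbifold of lines in $T^*\mathcal F$, with tautological class $L$. Then $-K_Z=2L$, and our algebra is $\bigoplus H^0(Z,kL)$. We have $L^3=c_1^2-c_2$, and $L^2D=c_1\cdot D$ for a divisor $D$ on $\mathcal F$.

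Let $E\subset Z$ be the surface swept out by the conormals of tangent lines, and $E'$ the one swept out by the lines through $P$. Their rulings have $L$-degree zero. One computes:
\[
\begin{array}{c|c|c|c|c|c}
\text{row}&c_1&c_2&L^3&E&E'\\\hline
14&5H/6&8/9&-7/36&3L-H/6&\\
12&H&13/8&-5/8&2L-H/2+B&L+H/2-3B/2
\end{array}
\]
Thus $3L=E+H/6$, respectively $18L=7E+4E'+(3H/2-B)$. So $L$ is an ample class plus a positive combination of these surfaces. We make $L$ nef by explicit flips.

Say that a curve $\gamma$ has \emph{type} $(a_1,a_2)$ if the cone $\Lambda$ over it is a Lagrangian suborbifold $(\C^2\setminus0)/(\mu_{m_1}\times\mu_{m_2})$, with coordinates $z_i$ of degrees $-a_i$. The conjugate coordinates $\zeta_i$ on $T^*\Lambda$ have degrees $a_i+1$. Graded symplectic formal neighbourhoods of $\Lambda$ are governed by the degree one part of $H^1(\Lambda,\mathrm{Sym}^{\ge2}T_\Lambda)$. This vanishes, since all degrees there exceed one.

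So the formal neighbourhood is the one in $T^*\Lambda$, and we may flip $\gamma$ by passing from $\{z\ne0\}$ to $\{\zeta\ne0\}$. The result is a proper algebraic orbifold \cite{Art}, with a flipped curve $\gamma^+$. The toric model gives two rules.
\begin{enumerate}
\item[(F1)] $LDD'$ increases by $-\dfrac{(D\cdot\gamma)(D'\cdot\gamma)}{(L\cdot\gamma)(a_1+1)(a_2+1)}$.
\item[(F2)] Let $\gamma'$ meet $\gamma$ at a point with isotropy of order $n$, where $\zeta_1,\zeta_2$ vanish on $\gamma'$ to orders $i_1,i_2$. Then the class of $\gamma'$ changes by the multiple of $\gamma$ that lowers $L\cdot\gamma'$ by $\frac1n\min_j\frac{i_j}{a_j+1}$. Its transform meets $\gamma^+$ on the $\zeta_j$-axis for which the minimum is attained.
\end{enumerate}

We flip the curves of Table \ref{tab:flips} in order. The entries are obtained as follows. The conormal of a smooth curve $C$ of multiplicity one has $L$-degree $C^2$ minus local terms. These are $1$ at a simple tangency, $3/2$ at the flex and $1/2$ at a node with multiplicities $(2,2)$. A transversal passage through a tacnode with multiplicities $(2,2)$ or $(2,3)$ contributes $1/4$ or $1/3$. A fibre with local group $G$ has degree $1/|G|$. In row 14, $\gamma_4$ is one third of a ruling of $E$.

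Rule (F2) gives the later degrees. In row 14, the isotropy group at $\gamma_2\cap\gamma_3$ forces $\gamma_3$ to be $z_1=\zeta_2=0$. In row 12, the curves $\gamma_1,\gamma_2,\gamma_3$ pass through one point in distinct directions. In the coordinates of $\gamma_1$, the other two are
\[z_1=c\,\zeta_1z_2^4+\cdots,\qquad\zeta_2=c'\zeta_1^2z_2^3+\cdots,\]
with different $c$ and $c'$. After the flip they therefore have contact $(3,4)$.

In each case the cone is smooth as an orbifold and has at most two special orbits. Their isotropy orders $A_1,A_2$ in $\C^*$ satisfy $L\cdot\gamma=-1/A_1A_2$. So the coarse cone is $\C^2\setminus0$, and $\gamma$ has type $(A_1/m_1,A_2/m_2)$, as listed.

Only four flipped curves meet a later $\gamma_i$. In row 14, $\gamma_2^+$ and $\gamma_3^+$ have degrees $1/12$ and $1/36$, with data $(n;i_1,i_2)=(3;1,1)$ and $(9;1,{\ge2})$. In row 12, $\gamma_1^+$ and $\gamma_2^+$ have degrees $1/9$ and $1/15$, with data $(6;1,{\ge2})$ and $(10;3,4)$. By (F2), all four end with degree zero.

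On the final model $Z'$, rule (F1) gives for row 14
\[L^2E=-\tfrac{13}{18}+\tfrac12+\tfrac7{36}+\tfrac1{54}+\tfrac1{108}=0,\qquad LEH=\tfrac12,\qquad L^3=\tfrac{23}{1320},\]
and for row 12
\begin{align*}
L^2E&=-\tfrac74+\tfrac43+\tfrac2{15}+\tfrac1{30}+\tfrac14=0,&LEH&=\tfrac13,\\
L^2E'&=-\tfrac18-\tfrac29+\tfrac29+\tfrac18=0,&LE'H&=\tfrac13.
\end{align*}
By the Hodge index theorem, $L$ is numerically a positive multiple of the ruling on $E$ and on $E'$. Curves outside these surfaces, other than the flipped ones, have non-negative degree by the expression for $L$ above. Hence $-K_{Z'}=2L$ is nef and big. The base point free theorem, applied on a projective resolution, shows that $L$ is semiample. So $X$ is the cone over a klt Fano variety, and is symplectic.

Let $Y'\to X$ be the crepant model defined by an ample class on $\mathcal F$, as in Lemma \ref{lem:open}. Its GIT quotients by $\C^*$ run an $L$-minimal model program from $Z$. Flips can only lower the $L$-degrees of other curves. So at every stage the negative curves are among the remaining $\gamma_i$, and they are disjoint. The program therefore consists of our flips in some order.

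It follows that $Y'$ has only the singularities of $T^*\mathcal F$ and of the charts $T^*\C^2/(\mu_{m_1}\times\mu_{m_2})$. These are resolvable, and uniquely so except at tacnodes. At a tacnode the local exceptional divisors belong to distinct global divisors $D_{w,e}$, and they span the local Picard group rationally. So a general combination of the $D_{w,e}$ that is ample in codimension two defines a symplectic resolution of $Y'$. This proves Proposition \ref{prop:exist}.\qed

\section{Elementary resolutions in dimension six}\label{sec:six}

\subsection{The quintic del Pezzo threefold}
Give $\C^2\otimes\C^3$ the product of a symplectic and an orthogonal form, and let $G$ be its Lagrangian Grassmannian. Let $Y_5$ be the Hamiltonian reduction of $T^*G$ by $\mathrm{PGL}_2$, taken with the Pl\"ucker polarization.

The corresponding reduction of $T^*\mathrm{Gr}(3,6)$ is the smooth quiver variety of the $3$-Kronecker quiver with dimension vector $(2,3)$. So $\mathrm{PGL}_2$ acts freely on semistable points, and $Y_5$ is a closed symplectic submanifold of a symplectic resolution. Hence it resolves a cone of weight one. It contains $T^*F$, where $F=G/\!\!/\mathrm{PGL}_2$.

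A Lagrangian is unstable when it contains $e\otimes W$ for a plane $W\subset\C^3$. These form a locus of codimension two. Consider the points $e\otimes W+e'\otimes W^\perp$ with $W$ non-degenerate and $e,e'$ independent. The destabilizing torus has weights $0,0,2,2$ on the conormal space to the orbit, so all these covectors are unstable. The other unstable orbits form finitely many families of dimension at most one. Their conormal bundles sweep out dimension at most seven, while the semistable part of the zero fibre has dimension nine. So $Y_5\setminus T^*F$ has codimension at least two.

The Picard group of $F$ is generated by $H=\OO_G(2)$, and $-K_F=2H$. The tangent bundle of $F$ is big. By \cite{HoL}, the only Fano threefolds of Picard number one with big tangent bundle are $\PP^3$, $Q^3$ and $V_5$. Hence $F=V_5$ and $b_2(Y_5)=1$.

General lines on $V_5$ have trivial normal bundle, so they lift to complete curves $c\subset T^*V_5$. These sweep out the exceptional divisor $E$, whose class is $3L-H$ by \cite{HLS}. Thus $E\cdot c=-1$, and $c$ meets exactly one other characteristic curve of $E$. This proves Theorem \ref{thm:six}(a).

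\subsection{Proof of Theorem \ref{thm:six}(b)}
If $\OO(X)_1\ne0$, then $X$ splits off a factor $\C^2$. By Sections \ref{sec:two} and \ref{sec:one}, an elementary fourfold of weight at most two is $T^*\PP^2$, or $T^*\PP^1\times\C^2$, or $\C^4$ with a single object. A point gives $T^*\PP^1\times\C^2$ and a line gives $T^*\PP^2$. The twisted cubic must then give $\Hilb_0^3$.

Now let $\OO(X)_1=0$. The number $b_2(Y)=1$ is $b_2(F_0)$ plus the number of attracting sets of codimension one. Suppose first that $\dim F_0>0$. Then the open attracting set has complement of codimension at least two, so it determines $X$. If $\dim F_0=3$, then $F_0$ is $\PP^3$, $Q^3$ or $V_5$ by \cite{HoL}.

Otherwise local cohomology in degree one gives $H^i(F_0,V)=0$ for all $i$. This is impossible on $\PP^1$. On $\PP^2$ it makes $V$ stable with $c_1=0$ and $c_2=2$. Such a bundle is determined by its smooth conic of jumping lines \cite{OSS}, so there is at most one such $X$. It is realized by $\Hilb^4_0$, whose source is the plane of homogeneous ideals with Hilbert function $(1,2,1)$.

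It remains to treat $Y=\C^6\cup D$, where $D$ is the closure of $Y_K$. Here $D$ is ample, and hence so is $N=\OO(D)|_K$. As in Lemma \ref{lem:poles}, polar parts identify the linear forms on $\C^6$ with $H^0(K,N)$. Since the Liouville form has no double pole along $D$, the image of $K$ in $\PP^5$ is isotropic for the contact structure. Thus $K$ is a curve or a surface.

\emph{Suppose that $K$ is a curve.} Its image is a rational normal quintic $c(t)$. Choose a moving symplectic frame $e_0=c,\ e_1=c',\ e_2,\dots,e_5$, with $e_i$ dual to $e_{5-i}$. Near $D$, write points of $\C^6$ as $\sum y_ie_i(t)$, choosing $t$ so that $y_1=0$. Then $y_0$ has a simple pole and the other $y_i$ are regular. Regularity of the Liouville form gives $v(y_5)\ge2$ and $v(y_4)\ge1$. Non-degeneracy of $\omega$ then shows that
\[t,\quad y_0y_4,\quad y_2,\quad y_3,\quad 1/y_0,\quad y_0^2y_5\]
are local coordinates along $D$. So the functions on $X$ do not depend on $y_0$ when $y_4=y_5=0$.

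Identify $a\in\C^6$ with the binary quintic $\omega(a,c(\cdot))$. We have shown that the line $a+\C c(t)$ is contracted whenever $a$ has a double root at $t$. These lines sweep out the discriminant hypersurface. The quintic $c(t)$ vanishes at $t$ to order at least three. So a general such line gives a pencil of residual cubics, that is, a triple cover of $\PP^1$. Its total ramification is four, of which at most two lies over the member $c(t)$. Hence each general contracted line meets at least two others. This is impossible in a Dynkin diagram.

\emph{Suppose that $K$ is a surface.} It is the source of a four-dimensional component of $Y^\iota$, which resolves a cone of weight one. By Lemma \ref{lem:config} it is a del Pezzo surface of degree at least five. So $N$ is very ample and $K\subset\PP^5$ is Legendrian.

Riemann--Roch gives $N^2+N\cdot c_1=10$, and the Hodge index theorem gives $N^2\le5$. So $K$ is the Veronese surface, the anticanonical quintic, or $\PP^1\times\PP^1$ with $N=\OO(1,2)$. For a Legendrian surface, the trivial bundle is an extension of the jet bundle $J^1N$ by its dual. Hence $\mathrm{ch}_2(J^1N)=0$, that is,
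\[3N^2-2N\cdot c_1+c_1^2-2c_2=0.\]
Only $\PP^1\times\PP^1$ satisfies this. The surface determines $\omega$ up to a scalar. It also determines $D$, by Lemma \ref{lem:val}, whose proof is the same over a threefold. So there is at most one such $X$. It is realized by $M_0(2,2)$, which has $\iota\ne1$, has no function of degree one, and has a larger symmetry group than $\Hilb_0^4$.

Finally, a divisorial elementary resolution is the only resolution of its cone, and the Mukai flops of $T^*\PP^2$ and $T^*\PP^3$ are isomorphic to these varieties.\qed

\clearpage
\section{Tables}

In Table \ref{tab:list}, lengths are one unless shown in square brackets, and length zero means omission. The parameters satisfy $a,a'\ge1$ and $b\ge0$. Members are general subject to the stated incidences. In rows 7--12, $Q$ is a conic, $P\notin Q$ and $P'\in Q$. In rows 9 and 10, read $A_1$ for $D_2$.

\begin{table}[htbp]
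\centering\small
\begin{tabular}{r|p{6.3cm}|p{3.0cm}|l}
&Configuration&Transversal types&$b_2$\\\hline\hline
1&On $\PP^1\times\PP^1$: three fibres of each ruling, with multiplicities forming spherical triples&two of type $D$ or $E$&rank\\
2&$y=x$, $x=0$, $(x=\infty)[i]$, $(y=1)[j]$, where $(i,j)=(1,a),(2,1),(2,2)$&$D_{a+5},\ E_7,\ E_8$&rank\\
3&$y=x^2$, $(y=1)[a]$&$A_{2a+5}$&$a+3$\\
4&$y=x^2$, $x=1$&$E_6$&4\\\hline
5&The quintic del Pezzo surface. The multiple $(-1)$-curves form disjoint paths in $K_5$, with multiplicities:&a summand for each path, and $A_1$ for each other vertex&rank\\
&\quad$(a+1)$&$D_{a+2}$&\\
&\quad$(2,2),\ (2,3),\ (2,4)$&$A_5,\ D_6,\ E_7$&\\
&\quad$(2,2,2),\ (2,2,3)$&$A_7,\ D_8$&\\
&\quad$(2,2,2,2),\ (2,2,2,3)$&$A_9,\ D_{10}$&\\
6&Points $P_1,P_2,P_3$ and lines $f_1\ni P_1$, $f_2\ni P_2$, with:&&rank${}+1$\\
&\quad$P_1[a]$&$A_{a+4}$&\\
&\quad$f_1[2]$ or $f_1[3]$&$D_6,\ E_7$&\\
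&\quad$P_1[2]$ and the line $P_2P_3$&$D_7$&\\\hline
7&$Q$ and three points on it, whose lengths are those of the legs of a $D$ or $E$ diagram $R$&$R+A_1$&rank\\
8&$Q$, $P[a]$, (a secant through $P$)$[a']$&$D_{a+2}+D_{a'+2}$&$a+a'+2$\\
9&$Q$, $P$, $P'[a]$, $PP'[b]$&$A_{2a+3}+D_{b+2}$&$a+b+3$\\
10&$Q$, $P[2]$, $P'$, $PP'[b]$&$E_6+D_{b+2}$&$b+5$\\
11&$Q$, $P$, a tangent, (a tangent through $P$)$[b]$&$D_{b+5}$&$b+4$\\
12&$Q$, $P$, $P'$, a tangent through $P$&$A_9$&5\\\hline
13&A nodal cubic, (its node)$[b]$&$D_{b+3}$&$b+2$\\
14&A cuspidal cubic and a point on it of length one or two&$A_5,\ E_6$&$3,\ 4$
\end{tabular}
\caption{Resolvable four-dimensional cones without circle action}\label{tab:list}
\end{table}

\begin{table}[htbp]
\centering\footnotesize
\begin{tabular}{c|c|p{3.0cm}|p{2.1cm}|c|c|c|c}
Row&&Fibre, or conormal of&Meets, with $(n;i_1,i_2)$&$L$&$H$&$B$&$A_1/m_1,\ A_2/m_2$\\\hline\hline
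14&$\gamma_1$&the flex line&&$-1/2$&1&&$1/1,\ 2/3$\\
&$\gamma_2$&the other tangent through the tacnode&&$-1/3$&1&&$1/2,\ 3/1$\\
&$\gamma_3$&fibre over the tacnode&$\gamma_2\,(6;1,\infty)$&$-1/18$&$1/3$&&$6/3,\ 3/1$\\
&$\gamma_4$&$\ell$&$\gamma_3\,(9;1,{\ge2})$&$-1/27$&$5/9$&&$3/1,\ 9/2$\\\hline
12&$\gamma_1$&$B$&&$-1$&0&$-1$&$1/2,\ 1/2$\\
&$\gamma_2$&the tangent at $P$&$\gamma_1\,(2;1,{\ge2})$&$-1/3$&1&$2/3$&$1/2,\ 3/2$\\
&$\gamma_3$&fibre over $B\cap Q$&$\gamma_1\,(2;1,{\ge2})$, $\gamma_2\,(6;3,4)$&$-1/10$&$4/5$&$1/5$&$2/2,\ 5/1$\\
&$\gamma_4$&the line from $P$ to the tacnode&&$-1/4$&1&1&$1/1,\ 4/1$\\
&$\gamma_5$&the other tangent through $s\cap\ell$&&$-1/2$&1&0&$1/1,\ 2/1$
\end{tabular}
\caption{The curves to be flipped, with their degrees at the time of the flip}\label{tab:flips}
\end{table}

\clearpage
\end{document}
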